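\documentclass[a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Joint spectral multipliers on Heisenberg type groups]{A characterization of $L^p$-bounded joint spectral multipliers on Heisenberg type groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a Heisenberg type group with layers of dimensions $d_1$ and $d_2$, and let $1<p<2(d_1-d_2-1)/(d_1-d_2+1)$. We prove that a band-limited convolution operator with radial kernel is bounded on $L^p(G)$ if and only if it is bounded on radial functions, and that this is equivalent to one convolution inequality on the center of $G$. This covers all joint spectral multipliers of the sub-Laplacian and the central derivatives that are compactly supported in the first variable. For functions of the sub-Laplacian alone we remove the support condition. In particular, we characterize all $L^p$-spectral multipliers on the Heisenberg group $\mathbb H_n$ for $n\ge3$ and $1<p<2-2/n$. The main step is an endpoint local smoothing estimate for horizontal spherical means.
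\end{abstract}

\section{Introduction}

\subsection{Statement of the main results}
Let $G$ be a Heisenberg type group. This means that $G=\R^{d_1}\times\R^{d_2}$ with the product
\[
(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']),
\]
where the bracket is bilinear and skew-symmetric, and the matrices defined by $\langle J_\mu x,x'\rangle=\langle\mu,[x,x']\rangle$ satisfy $J_\mu^2=-|\mu|^2$ for all $\mu\in\R^{d_2}$. We write $d_1=2n$, $d=d_1+d_2$ and $Q=d_1+2d_2$. For $d_2=1$ one obtains the Heisenberg group $\mathbb H_n$. Let $X_j$ be the left-invariant vector field that equals $\partial_{x_j}$ at the origin, and put
\[
L=-(X_1^2+\dots+X_{d_1}^2),\qquad \U=-i\nabla_u .
\]
We call a function on $G$ \textit{radial} if it depends only on $|x|$ and $u$. The joint spectral multipliers $F(L,\U)$ are exactly the $L^2$-bounded convolution operators with radial kernels. They include the operators $F(L)$.

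Much is known about conditions on $F$ which imply $L^p$-boundedness. Let $\eta$ be a smooth function supported in $[1/4,4]$ with $\sum_{k\in\Z}\eta(4^{-k}\lambda)=1$ for $\lambda>0$, and consider the condition
\begin{equation}\label{eq:sob}
\sup_{t>0}\norm{\eta F(t\,\cdot\,)}_{L^2_s(\R)}<\infty .
\end{equation}
It implies that $F(L)$ is bounded for all $1<p<\infty$ if $s>Q/2$, by Christ \cite{Ch91} and Mauceri and Meda \cite{MaMe90}, and even if $s>d/2$, by Müller and Stein \cite{MuSt94} and Hebisch \cite{He93}. Joint multipliers of Marcinkiewicz type were treated by Müller, Ricci and Stein \cite{MRS}. For an individual exponent $p$, one needs $s\ge d|1/p-1/2|$ \cite{MMN23}. Niedorf \cite{Ni24} showed that $s>d(1/p-1/2)$ suffices for $1<p\le2(d_2+1)/(d_2+3)$, and extended this to Métivier groups in \cite{Ni25}. His method does not apply to $\mathbb H_n$, where there is no restriction theorem \cite{Mu90}. That case was recently treated by Müller, Niedorf, Seeger and Stovall \cite{MNSS}, for $1<p\le2(d+1)/(d+4)$. They ask for endpoint results and for extensions to Heisenberg type groups.

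All of these theorems give sufficient conditions. On $\R^d$ with $d\ge4$, Heo, Nazarov and Seeger \cite{HNS} found a condition which is also necessary. They proved that for $1<p<2(d-1)/(d+1)$ a radial Fourier multiplier is bounded on $L^p$ as soon as it is bounded on radial functions, and that this can be tested on the dilates of a single function. See \cite{GaSe08} for the action on radial functions, \cite{Cl18} for dimensions three and four, and \cite{De24} for spheres.

Our aim is a theorem of this kind on $G$. As $F(\lambda,\mu)$ may depend on $\mu$ in an arbitrary way, the criterion has to contain a multiplier norm on the center. For a kernel $\K$ on $G$, put
\[
\K*_2g(x,u)=\int_{\R^{d_2}}\K(x,u-v)g(v)\,dv,\qquad
\norm{\K}_{[p]}=\sup_{g\ne0}\frac{\norm{\K*_2g}_{L^p(G)}}{\norm{g}_{L^p(\R^{d_2})}} .
\]
The group law of $G$ plays no role in this norm. If there were no center, it would be the $L^p$-norm of $\K$. Throughout the paper we assume that
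\begin{equation}\label{eq:range}
d_1-d_2\ge4,\qquad 1<p<\frac{2(d_1-d_2-1)}{d_1-d_2+1}.
\end{equation}
We write $\K_F$ for the convolution kernel of $F(L,\U)$ or $F(L)$, and $L^p_{\mathrm{rad}}$ for the space of radial functions in $L^p(G)$.

\begin{theorem}\label{thm:joint}
Assume \eqref{eq:range}. For every bounded Borel function $F$ supported in $[1/4,4]\times\R^{d_2}$,
\[
\norm{F(L,\U)}_{L^p\to L^p}\sim\norm{F(L,\U)}_{L^p_{\mathrm{rad}}\to L^p}\sim\norm{\K_F}_{[p]}.
\]
The constants depend only on $G$ and $p$. In particular, the three quantities are finite or infinite together.
\end{theorem}

No regularity of $F$ in either variable is assumed. For functions of $L$ alone, no support condition is needed either.

\begin{theorem}\label{thm:spectral}
Assume \eqref{eq:range} and $d_1\ge3d_2-1$. For every bounded Borel function $F$ on $(0,\infty)$,
\[
\norm{F(L)}_{L^p\to L^p}\sim\norm{F(L)}_{L^p_{\mathrm{rad}}\to L^p}\sim\sup_{t>0}\norm{\K_{\eta F(t\,\cdot\,)}}_{[p]}.
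\]
In particular, this holds on $\mathbb H_n$ for $n\ge3$ and $1<p<2-2/n$.
\end{theorem}

By the Radon--Hurwitz bound $d_2\le2\log_2d_1+1$, the assumptions on the dimensions exclude only finitely many pairs $(d_1,d_2)$. Among the excluded groups are $\mathbb H_1$ and $\mathbb H_2$. We do not claim that the range of $p$ is optimal. It is $1/p-1/2>1/(d_1-d_2-1)$, and we show in Section~\ref{sec:remarks} that Theorem~\ref{thm:joint} fails for $0<1/p-1/2<1/(2d_1)$.

The criterion is easy to apply, because $\norm{\K}_{[p]}$ can be interpolated between $p=1$ and $p=2$, and $\norm{\K_F}_{[2]}$ is an $L^2$-average of $F$ rather than its supremum. This yields the multiplier theorems of \cite{Ni24,MNSS} at the critical exponent itself, in our range.

\begin{corollary}\label{cor:sob}
Under the assumptions of Theorem~\ref{thm:spectral}, condition \eqref{eq:sob} with $s=d(1/p-1/2)$ implies that $F(L)$ is bounded on $L^p(G)$.
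\end{corollary}

The corresponding statement on $\R^d$ is false. Indeed, a multiplier that behaves like $(1-\lambda)_+^{s-1/2}|\log(1-\lambda)|^{-1/p}$ near $\lambda=1$ lies in $L^2_s$, while its Euclidean kernel is not in $L^p$. The range of $p$ in Corollary~\ref{cor:sob} is larger than that of \cite{Ni24} when $d_1>2d_2+2$, and larger than that of \cite{MNSS} when $n\ge6$.

For the twisted Laplacians $L^\mu$, that is, for special Hermite expansions, the criterion becomes a plain size condition. The notation is explained in Section~\ref{sec:spec}.

\begin{corollary}\label{cor:twisted}
Assume \eqref{eq:range}. Uniformly in $\mu\ne0$ and in bounded functions $F$ supported in $[1/4,4]$,
\[
\norm{F(L^\mu)}_{L^p(\R^{d_1})\to L^p(\R^{d_1})}\sim\Big\|\sum_{k}F([k]|\mu|)\varphi_k^\mu\Big\|_{L^p(\R^{d_1})}.
\]
\end{corollary}

\subsection{Structure of the proof}
The arguments of \cite{Ni24} start from a restriction estimate, and those of \cite{MNSS} from a parametrix for the wave equation. We use neither. Let $\sigma_r$ be the uniform probability measure on the horizontal sphere $\{(x,0):|x|=r\}$. A radial kernel is a superposition of these spheres, with coefficients that are convolution operators on the center. These coefficients commute with every translation of $G$. They can therefore be split off, and they produce the norm $\norm{\K}_{[p]}$.

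What remains is one inequality for the spheres. Let $\Psi$ be the compactly supported radial function with vanishing moments constructed in Section~\ref{sec:spec}, and put
\[
\A f(z,r)=f*\Psi*\sigma_r(z),\qquad d\nu(z,r)=r^{d_1-1}\,dz\,dr\quad\text{on }G\times(0,\infty).
\]

\begin{theorem}\label{thm:ls}
Assume \eqref{eq:range}, and let $q=p'$. Then $\norm{\A f}_{L^q(\nu)}\lesssim\norm{f}_{L^q(G)}$.
\end{theorem}

This is a local smoothing estimate, without loss and for all radii at once, for the spherical means studied in \cite{NeTh97,MuSe04,RSS22}. The idea of decomposing into smoothed spheres, and of proving an $L^2$-estimate for families of spheres of bounded density, is taken from \cite{HNS}. On $G$ there are three additional difficulties.

First, the spheres have codimension $1+d_2$, and the group law tilts them. The natural boxes thus depend on the radius, and the level sets of $\A f$ behave like sets of dimension $1+d_2$. Second, to compensate for this we need decay also in the central directions. We obtain it from an exact formula for $\sigma_r*\sigma_{r'}$. Third, convolution with $\sigma_r$ has fold singularities \cite{MuSe04}, so that the expected $L^2$-bound for fixed $r$ is false. We replace it by a bound on columns over cubes in the first layer, which follows from a virial identity. We run the argument in dual form, where a short bootstrap takes the place of the density decomposition of \cite{HNS}.

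To prove Theorem~\ref{thm:spectral}, we show that the part of the operator coming from large radii gains a power when it is averaged over large balls. The dyadic pieces are then combined by means of the sharp maximal function, in the manner of \cite{Se88,PRS11}.

\subsection{Structure of the paper}
Section~\ref{sec:spec} collects preliminaries. The two estimates for the spheres are proved in Sections~\ref{sec:local} and~\ref{sec:two}, and Theorem~\ref{thm:ls} in Section~\ref{sec:ls}. Section~\ref{sec:joint} contains the proofs of Theorem~\ref{thm:joint} and Corollary~\ref{cor:twisted}. Theorem~\ref{thm:spectral} and Corollary~\ref{cor:sob} are proved in Sections~\ref{sec:spectral} and~\ref{sec:sob}. We comment on the range of $p$ in Section~\ref{sec:remarks}.

\subsection{Notation}
We put
\[
q=p',\qquad\vt=\frac1p-\frac12,\qquad\gamma=\frac{d_1-d_2-3}2,\qquad q_*=2+\frac2\gamma .
\]
Then \eqref{eq:range} says that $\gamma>0$ and $q_*<q<\infty$. Convolution is $f*\K(z)=\int f(w)\K(w^{-1}z)\,dw$. We denote by $B(a)$ the closed Carnot--Carathéodory ball of radius $a$ about the identity, by $M$ the maximal operator over the balls $zB(a)$, and we let
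\[
S_ah(z)=\Big(\frac1{|B(a)|}\int_{B(a)}|h(zw)|^2\,dw\Big)^{1/2}.
\]
The operator $S_a$ is a contraction on $L^q$. For $b\le a$ we have $S_ah\lesssim S_{2a}S_bh$, and hence
\begin{equation}\label{eq:mono}
\norm{S_ah}_q\lesssim\norm{S_bh}_q .
\end{equation}
Implicit constants depend only on $G$, $p$ and the fixed cut-off functions. The number $\eps>0$ may change from line to line.

\section{Spectral theory and radial kernels}\label{sec:spec}

For the facts in this paragraph, see \cite[Section 2]{Ni24} and \cite{Th93}. Let $f^\mu(x)=\int f(x,u)e^{-i\langle\mu,u\rangle}du$. Then $(X_jf)^\mu=X_j^\mu f^\mu$, where $X_j^\mu=\partial_j+\frac i2\langle J_\mu x,e_j\rangle$. For $\mu\neq0$, the operator $L^\mu=-\sum_j(X_j^\mu)^2$ has the eigenvalues $[k]|\mu|$, where $[k]=2k+n$ and $k\in\N=\{0,1,\dots\}$. Each eigenspace has an orthonormal basis of Schwartz functions. The projection $\Pi_k^\mu$ onto it is the twisted convolution with
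\[
\varphi_k^\mu(x)=(|\mu|/2\pi)^nL_k^{n-1}(|\mu||x|^2/2)\,e^{-|\mu||x|^2/4}.
\]
These functions form an orthogonal basis of the radial functions in $L^2(\R^{d_1})$, and
\begin{equation}\label{eq:lag}
\norm{\varphi_k^\mu}_2^2=\varphi_k^\mu(0)\sim|\mu|\,([k]|\mu|)^{n-1}.
\end{equation}
We have
\begin{equation}\label{eq:exp}
\K_F^\mu=\sum_kF([k]|\mu|,\mu)\varphi_k^\mu,\qquad
(f*\sigma_r)^\mu=\sum_k\frac{\varphi_k^\mu(r)}{\varphi_k^\mu(0)}\,\Pi_k^\mu f^\mu ,
\end{equation}
where $\varphi_k^\mu(r)$ is the value on the sphere $|x|=r$. In particular, radial kernels commute under convolution.

If $m$ is an even Schwartz function, then $m(\sqrt L)$ has a Schwartz kernel \cite{Hu84}. If moreover $\hat m$ is supported in $[-a,a]$, then by finite propagation speed \cite{Me84} this kernel is supported in $B(a)\subseteq\{|x|\le a,\ |u|\le a^2\}$.

Fix an even, non-negative, non-zero function $\hat\psi_0\in C_c^\infty((-1/2,1/2))$. Then $\psi_0>0$ on $[-3,3]$. Put
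\[
\psi(\lambda)=\lambda^d\psi_0(\sqrt\lambda),\qquad\Psi=\K_\psi .
\]
The function $\Psi$ is smooth, real, even, radial and supported in $B(1/2)$. Since $\Psi*\Psi$ is $L^{2d}$ applied to a compactly supported function, it is orthogonal to all polynomials of degree less than $2d$. We also fix $\tilde\eta\in C_c^\infty((1/5,5))$ with $\tilde\eta\psi=1$ on $[1/4,4]$.

Finally we note three properties of $\norm{\cdot}_{[p]}$. It does not increase if $\K$ is multiplied by an indicator function of $x$. It is invariant under modulations in $u$, so that multiplication by $\zeta(u/t)$ is bounded uniformly in $t>0$ when $\zeta\in C_c^\infty(\R^{d_2})$. By the theorems of Plancherel and Riesz--Thorin,
\begin{equation}\label{eq:RT}
\norm{\K}_{[2]}=\operatorname*{ess\,sup}_\mu\norm{\K^\mu}_2,\qquad\norm{\K}_{[p]}\le\norm{\K}_1^{2\vt}\norm{\K}_{[2]}^{1-2\vt}.
\end{equation}

\section{A local $L^2$-estimate}\label{sec:local}

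The following lemma is proved with a Morawetz multiplier; compare \cite{FaVe09}.

\begin{lemma}\label{lem:virial}
Let $\mu\ne0$ and let $v\in L^2(\R^{d_1})$ satisfy $L^\mu v=\lambda v$. Then for all $x_0\in\R^{d_1}$ and $\ell>0$,
\[
\int_{|x-x_0|\le\ell}|v|^2\,dx\lesssim\ell\,|\mu|\,\lambda^{-1/2}\norm{v}_2^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $v$ is a Schwartz function. Write $X^\mu v=(X_j^\mu v)_j$, so that $\norm{X^\mu v}_2^2=\lambda\norm{v}_2^2$. Let $\phi=(\ell^2+|x-x_0|^2)^{1/2}$. The operator $Y=\sum_j(\partial_j\phi)X_j^\mu+\frac12\Delta\phi$ is skew-symmetric. Hence
\[
\Re\sum_l\langle X_l^\mu v,X_l^\mu Yv\rangle=\lambda\Re\langle v,Yv\rangle=0 .
\]
We have
\[
X_l^\mu Y=YX_l^\mu+\sum_j(\partial_j\partial_l\phi)X_j^\mu+\sum_j(\partial_j\phi)[X_l^\mu,X_j^\mu]+\tfrac12\partial_l\Delta\phi .
\]
The commutators are constants and form a matrix of norm $|\mu|$. Using $|\nabla\phi|\le1$ and $2\Re(\bar vX_l^\mu v)=\partial_l|v|^2$, we obtain
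\[
\int\sum_{j,l}(\partial_j\partial_l\phi)X_l^\mu v\,\overline{X_j^\mu v}\,dx-\frac14\int(\Delta^2\phi)|v|^2\,dx\le|\mu|\lambda^{1/2}\norm{v}_2^2 .
\]
The Hessian of $\phi$ is at least $\ell^2\phi^{-3}$, and
\[
-\Delta^2\phi=(d_1-1)(d_1-3)\phi^{-3}+6(d_1-3)\ell^2\phi^{-5}+15\ell^4\phi^{-7}>0 .
\]
It follows that
\[
\int_{|x-x_0|\le2\ell}\big(|X^\mu v|^2+\ell^{-2}|v|^2\big)\,dx\lesssim\ell|\mu|\lambda^{1/2}\norm{v}_2^2 .
\]
It remains to use the identity $\lambda\int\zeta|v|^2=\int\zeta|X^\mu v|^2-\frac12\int(\Delta\zeta)|v|^2$, with a bump function $\zeta$ adapted to this ball.
\end{proof}

\begin{proposition}\label{prop:column}
If $I\subseteq\R^{d_1}$ is a cube of side length $\ell$, then
\[
\int_{\{x\in I\}}|\A f(x,u,r)|^2\,d\nu\lesssim\ell\,\norm{f}_2^2 .
\]
\end{proposition}

\begin{proof}
Fix $\mu$ and put $\lambda_k=[k]|\mu|$. By \eqref{eq:exp}, the orthogonality of the $\varphi_k^\mu$, and \eqref{eq:lag},
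\[
\int_0^\infty|(\A f)^\mu(x,r)|^2r^{d_1-1}\,dr\sim\sum_k\frac{\psi(\lambda_k)^2}{|\mu|\lambda_k^{n-1}}\,|\Pi_k^\mu f^\mu(x)|^2 .
\]
By Lemma~\ref{lem:virial}, the integral of this over $I$ is at most
\[
C\ell\sum_k\psi(\lambda_k)^2\lambda_k^{1/2-n}\norm{\Pi_k^\mu f^\mu}_2^2\lesssim\ell\norm{f^\mu}_2^2 .
\]
Now integrate in $\mu$ and apply Plancherel's theorem.
\end{proof}

\section{The convolution of two horizontal spheres}\label{sec:two}

On $\mathbb H_n$, the next lemma is a form of the classical product formula for Laguerre functions; see \cite{Ko77}.

\begin{lemma}\label{lem:heron}
The measure $\sigma_r*\sigma_{r'}$ has the density $c\,(rr'|x|)^{2-d_1}P(x,u)_+^\gamma$, where $c$ depends only on $d_1,d_2$ and
\begin{align*}
P(x,u)&=4r^2|x|^2-(r^2+|x|^2-r'^2)^2-16|u|^2\\
&=4r^2r'^2-(r^2+r'^2-|x|^2)^2-16|u|^2 .
\end{align*}
\end{lemma}

\begin{proof}
Up to a constant, the density at $(x,u)$ is
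\[
r'^{\,2-d_1}\int\delta\big(r^2+|x|^2-r'^2-2\langle x,y\rangle\big)\,\delta\big(u-\tfrac12[y,x]\big)\,d\sigma_r(y).
\]
The vectors $x,J_{e_1}x,\dots,J_{e_{d_2}}x$ are orthogonal and have length $|x|$. Thus $\xi=(\langle x,y\rangle,[y,x])/(r|x|)$ is distributed like the projection of a random unit vector in $\R^{d_1}$ onto $\R^{1+d_2}$, which has the density $c(1-|\xi|^2)_+^\gamma$. The integral is therefore a constant multiple of
\[
(r|x|)^{-1-d_2}\big(P/(4r^2|x|^2)\big)_+^\gamma .
\]
The claim follows, since $1+d_2+2\gamma=d_1-2$.
\end{proof}

Note that $P$ is symmetric in $r$ and $r'$, so that
\begin{equation}\label{eq:P}
P(x,u)\le4\min(r,r')^2|x|^2-16|u|^2 .
\end{equation}
With respect to $\nu$, the operator $\A\A^*$ has the kernel $\Gamma_{r,r'}(z'^{-1}z)$, where
\[
\Gamma_{r,r'}=\Psi*\Psi*\sigma_r*\sigma_{r'} .
\]

\begin{proposition}\label{prop:gamma}
Let $1\le r'\le r$. Then $\Gamma_{r,r'}$ is supported where
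\begin{equation}\label{eq:supp}
\big||x|-r\big|\le r'+1,\qquad|u|\lesssim r'(1+|x|),
\end{equation}
and it satisfies
\begin{equation}\label{eq:decay}
|\Gamma_{r,r'}(x,u)|\lesssim\big(rr'(1+|x|)\big)^{-(d-1)/2}.
\end{equation}
\end{proposition}

\begin{proof}
The function $\Psi*\Psi$ is supported in $W=\{|x'|\le1,\ |u'|\le1\}$. Together with the triangle inequality and \eqref{eq:P}, this gives \eqref{eq:supp}.

Observe that $2-d_1+\gamma=-(d-1)/2$. By \eqref{eq:P}, the density in Lemma~\ref{lem:heron} is $O((rr')^{-(d-1)/2}|x|^{-1-d_2})$. This bound is locally integrable, which proves \eqref{eq:decay} for $|x|\le2$.

Now fix $z=(x,u)$ with $|x|\ge2$ and $\Gamma_{r,r'}(z)\ne0$, and put $H=rr'|x|$. For $w=(x',u')\in W$ let
\[
A(w)=P(w^{-1}z)/H,\qquad b(w)=(|x-x'|/|x|)^{2-d_1}.
\]
Then
\[
\Gamma_{r,r'}(z)=cH^{-(d-1)/2}\int_W(\Psi*\Psi)(w)\,b(w)A(w)_+^\gamma\,dw,
\]
and we have to show that the integral is $O(1)$.

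Write $HA=4r^2r'^2-V_1^2-16|V_2|^2$, where
\[
V_1=r^2+r'^2-|x-x'|^2,\qquad V_2=u-u'-\tfrac12[x',x].
\]
The first derivatives of $V_1,V_2$ on $W$ are $O(|x|)$, their second derivatives are $O(1)$, and $|x|\le3rr'$. Since $A$ is positive somewhere on $W$, it follows that $|V_1|+|V_2|\lesssim rr'$ on all of $W$. Hence $A$ is a polynomial of degree at most $4$ whose derivatives of positive order are $O(1)$ on $W$.

If $A(0)$ is at most a large constant, then the integrand is bounded. Otherwise $A\sim A(0)$ on $W$. By \eqref{eq:P} we have $A(0)\lesssim|x|$, so that $|\partial^\alpha b|\lesssim A(0)^{-|\alpha|}$. The chain rule gives $|\partial^\alpha A^\gamma|\lesssim A(0)^{\gamma-|\alpha|/4}$. As $2d\ge4\gamma$, the derivatives of order $2d$ of $bA^\gamma$ are $O(1)$. We conclude by Taylor's theorem and the vanishing moments of $\Psi*\Psi$.
\end{proof}

\section{The endpoint local smoothing estimate}\label{sec:ls}

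Let $R\in2^\N$ and $1\le\ell\le2R$. A \textit{box of type $(R,\ell)$} is a set of the form
\[
\mathcal B=\{(z_0(x,u),r):|x|\le\ell,\ |u|\le\ell R,\ |r-r_0|\le\ell,\ R\le r\le2R\},
\]
where $z_0\in G$ and $R\le r_0\le2R$. We give it the weight $\omega(\mathcal B)=R^{d-1}\ell^{1+d_2}$.

The values of $\A f$ on $\mathcal B$ depend only on the restriction of $f$ to a set $\Omega(\mathcal B)\subseteq G$ with
\begin{equation}\label{eq:influence}
|\Omega(\mathcal B)|\lesssim\omega(\mathcal B).
\end{equation}
Indeed, $\Psi*\sigma_r$ is supported where $||x|-r|\le1$ and $|u|\lesssim r$. By the group law, we may take $\Omega(\mathcal B)=z_0\{||x|-r_0|\le C\ell,\ |u|\le C\ell R\}$.

For a bounded measurable set $E\subseteq G\times[1,\infty)$, we define its density by
\[
D(E)=1+\sup_{\mathcal B}\frac{\nu(E\cap\mathcal B)}{\omega(\mathcal B)}<\infty .
\]

\begin{lemma}\label{lem:L2}
If $|g|\le\one_E$, then $\norm{\A^*g}_2^2\lesssim D(E)^{1/(1+\gamma)}\nu(E)$.
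\end{lemma}

\begin{proof}
Let $D=D(E)$ and $\ell_0=D^{1/(1+\gamma)}$. We partition $\R^{d_1}$ into a grid of cubes $I$ of side length $\ell_0$, and put $g_I=g\one_{\{x\in I\}}$. By Proposition~\ref{prop:column} and duality,
\begin{equation}\label{eq:diag}
\sum_I\norm{\A^*g_I}_2^2\lesssim\ell_0\,\nu(E).
\end{equation}
If $g$ is supported where $r\le\ell_0$, then the supports of the functions $\A^*g_I$ have bounded overlap, and we are done. So we may assume that $g$ is supported where $r>\ell_0$.

We expand $\norm{\A^*g}_2^2$ into the terms $\langle\A^*g_I,\A^*g_{I'}\rangle$. Pairs of cubes that touch are controlled by \eqref{eq:diag}. For the other pairs, by symmetry, it suffices to show that for fixed $z=(x,u)$ and $r>\ell_0$,
\begin{equation}\label{eq:row}
\int_{E\cap\{\ell_0<r'\le r,\ |x-x'|\ge\ell_0\}}|\Gamma_{r,r'}(z^{-1}z')|\,d\nu(z',r')\lesssim D\ell_0^{-\gamma},
\end{equation}
because $D\ell_0^{-\gamma}=\ell_0$. Density is invariant under left translations, so we may take $z=0$. Let $R\le r<2R$, and consider the part of the integral where $R'\le r'<2R'$. Here $R,R'\in2^\N$ and $\ell_0/2\le R'\le R$. We shall use that $(d-1)/2-1-d_2=\gamma$.

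Suppose first that $R'\ge R/8$. We split dyadically into the regions $|x'|\sim\ell$, where $\ell_0\le\ell\lesssim R$. By \eqref{eq:supp}, we have $|u'|\lesssim\ell R$ and $|r-r'|\lesssim\ell$ on such a region. It is thus covered by $O(1)$ boxes of type $(R',\min(\ell,R'))$. By \eqref{eq:decay}, it contributes at most a constant times
\[
DR^{d-1}\ell^{1+d_2}(R^2\ell)^{-(d-1)/2}=D\ell^{-\gamma}.
\]
The sum over $\ell$ is $O(D\ell_0^{-\gamma})$.

Now suppose that $R'<R/8$. Then $|x'|\sim R$, $||x'|-r|\lesssim R'$ and $|u'|\lesssim RR'$. The shell in $x'$ is covered by $O((R/R')^{d_1-1})$ balls of radius $R'$. On such a ball, with center $x_0$, we have $|[x_0,x']|\lesssim RR'$. Hence the part of our region over this ball is covered by $O((R/R')^{d_2})$ boxes of type $(R',R')$. The contribution is at most a constant times
\[
(R/R')^{d-1}\,DR'^{\,d-1}R'^{\,1+d_2}\,(R^2R')^{-(d-1)/2}=DR'^{-\gamma}.
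\]
Summing over $R'\ge\ell_0/2$, we obtain \eqref{eq:row}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ls}]
The radii $r\le1$ are trivial, so we restrict $\nu$ to $r\ge1$. Let $f\in L^2(G)$ with $|f|\le1$. Then $|\A f|\le\norm{\Psi}_1$. Let $0<\lambda\le\norm{\Psi}_1$, let $E$ be a bounded measurable subset of $\{|\A f|>\lambda\}$, and put $D=D(E)$.

Given a box $\mathcal B$, we test $\A f$ against $g=\one_{E\cap\mathcal B}\,\A f/|\A f|$. By \eqref{eq:influence} and Lemma~\ref{lem:L2},
\[
\lambda\,\nu(E\cap\mathcal B)\le\norm{f}_{L^2(\Omega(\mathcal B))}\norm{\A^*g}_2\lesssim\big(\omega(\mathcal B)\,D^{1/(1+\gamma)}\nu(E\cap\mathcal B)\big)^{1/2}.
\]
Taking the supremum over $\mathcal B$, we find $D\lesssim\lambda^{-2}D^{1/(1+\gamma)}$. Since $D$ is finite, this gives $D^{1/(1+\gamma)}\lesssim\lambda^{-2/\gamma}$.

Testing in the same way on all of $E$, we get
\[
\nu(E)\lesssim\lambda^{-2}D^{1/(1+\gamma)}\norm{f}_2^2\lesssim\lambda^{-q_*}\norm{f}_2^2 .
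\]
Thus $\A$ is of restricted weak type $(q_*,q_*)$. It is also bounded on $L^\infty$. By the Marcinkiewicz interpolation theorem, it is bounded on $L^q$ for all $q>q_*$.
\end{proof}

For large radii there is a gain after averaging.

\begin{proposition}\label{prop:gain}
There is $\eps>0$ such that for all $a\ge1$,
\[
\Big(\int_a^\infty\norm{S_a(\A f(\cdot,r))}_q^q\,r^{d_1-1}\,dr\Big)^{1/q}\lesssim a^{-\eps}\norm{f}_q .
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:ls}, this holds with $\eps=0$ for every exponent larger than $q_*$. The left-hand side is the norm of a linear operator with values in $L^q(\nu;L^2(B(a)))$, where $B(a)$ carries the normalized measure. By interpolation, it suffices to prove a gain for $q=\infty$.

Let $|f|\le1$, $r\ge a$ and $z\in G$. The set $zB(a)\times\{r\}$ lies in a box of type $(R,a)$ with $R\sim r$. By \eqref{eq:influence}, we may therefore assume that $\norm{f}_2^2\lesssim r^{d-1}a^{1+d_2}$. By Schur's test and \eqref{eq:decay},
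\[
S_a(\A f(\cdot,r))(z)^2\le\norm{f}_2^2\sup_{w\in B(a)}\frac1{|B(a)|}\int_{B(a)}|\Gamma_{r,r}(w'^{-1}w)|\,dw'\lesssim a^{1+d_2}a^{-(d-1)/2}.
\]
Here we used $(d-1)/2<d_1$. The right-hand side equals $a^{-\gamma}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:joint}}\label{sec:joint}

\begin{proposition}\label{prop:key}
Let $\K\in L^2(G)$ be radial.
\begin{enumerate}
\item The operator $f\mapsto f*\Psi*\K$ has norm $O(\norm{\K}_{[p]})$ on $L^q$, $L^p$ and $L^2$.
\item If $a\ge1$ and $\K(x,u)=0$ for $|x|\le a$, then
\[
\norm{S_a(f*\Psi*\K)}_q\lesssim a^{-\eps}\norm{\K}_{[p]}\norm{f}_q .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\K(x,u)=k_{|x|}(u)$, and let $f\in C_c^\infty(G)$. For functions $h$ on $\R^{d_2}\times(0,\infty)$, put
\[
Vh=|S^{d_1-1}|\int_0^\infty h(\cdot,r)*k_r\;r^{d_1-1}\,dr .
\]
Up to a constant, $V$ is the transpose of the operator $g\mapsto(k_r(-\,\cdot\,)*g)_{r>0}$. Hence $V$ maps $L^q(r^{d_1-1}du\,dr)$ to $L^q(\R^{d_2})$ with norm $O(\norm{\K}_{[p]})$. Using polar coordinates, and the fact that $(0,u)$ is central, we obtain
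\begin{equation}\label{eq:V}
(f*\Psi*\K)\big((x,u)w\big)=V\big[(v,r)\mapsto\A f((x,v)w,r)\big](u)
\end{equation}
for all $w\in G$.

Take $w=0$, integrate the $q$-th power in $u$ and $x$, and apply Theorem~\ref{thm:ls}. This gives the $L^q$-bound in (1). The transposed operator is of the same form, with the kernel $\K(x,-u)$, which has the same norm. The $L^p$-bound follows by duality, and the $L^2$-bound by interpolation.

By the theorem of Marcinkiewicz and Zygmund, $V$ extends with the same norm to functions with values in the Hilbert space $L^2(B(a),dw)$. So (2) follows from \eqref{eq:V} and Proposition~\ref{prop:gain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:joint}]
We have $F(L,\U)f=(\tilde\eta(L)f)*\Psi*\K_F$, and $\tilde\eta(L)$ is bounded on $L^p$. Proposition~\ref{prop:key} thus gives $\norm{F(L,\U)}_{L^p\to L^p}\lesssim\norm{\K_F}_{[p]}$.

Conversely, let $\Phi=\K_{\tilde\eta\psi}$, which is a radial Schwartz function. Then $\K_F*_2g=F(L,\U)(\Phi*_2g)$, the function $\Phi*_2g$ is radial, and $\norm{\Phi*_2g}_p\lesssim\norm{g}_p$. Hence $\norm{\K_F}_{[p]}\lesssim\norm{F(L,\U)}_{L^p_{\mathrm{rad}}\to L^p}$.
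\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twisted}]
Let $\times$ denote the twisted convolution with parameter $\mu$. We apply Theorem~\ref{thm:ls} to $f(x)e^{i\langle\mu,u\rangle}\zeta(u/t)$, with $f,\zeta\in C_c^\infty$, and restrict to a bounded range of radii. Letting $t\to\infty$ and then removing the restriction, we get
\[
\int_0^\infty\norm{f\times\Psi^\mu\times\sigma_r}_q^q\,r^{d_1-1}\,dr\lesssim\norm{f}_q^q .
\]
By Hölder's inequality in $r$, it follows that $\norm{f\times\Psi^\mu\times K}_q\lesssim\norm{K}_p\norm{f}_q$ for radial $K$. We take $K=\sum_kF([k]|\mu|)\varphi_k^\mu$ and note that $\tilde\eta(L^\mu)$ has a kernel that is uniformly in $L^1$. The upper bound follows on $L^q$, and by duality on $L^p$. The lower bound holds since $K=F(L^\mu)\Phi^\mu$ and $\norm{\Phi^\mu}_p\lesssim1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:spectral}}\label{sec:spectral}

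Given $F$ supported in $[1/4,4]$, let $m(\tau)=(\tilde\eta F)(\tau^2)$. We take an even Littlewood--Paley decomposition $m=\sum_{j\ge0}m^{(j)}$, where the Fourier transform of $m^{(j)}$ is supported in $\{|t|\le2^{j+1}\}$, and in $\{|t|\ge2^{j-1}\}$ if $j\ge1$. Then
\begin{equation}\label{eq:Kj}
\K_F=\sum_{j\ge0}\K_j,\qquad\K_j=\text{ the kernel of }\psi(L)\,m^{(j)}(\sqrt L),
\end{equation}
and $\K_j$ is supported in $B(2^{j+2})$. By \eqref{eq:lag} and \eqref{eq:exp},
\begin{equation}\label{eq:planch}
\norm{\K_j^\mu}_2^2\sim|\mu|\sum_k\lambda_k^{n-1}\psi(\lambda_k)^2\big|m^{(j)}(\sqrt{\lambda_k})\big|^2,\qquad\lambda_k=[k]|\mu| .
\end{equation}

Proposition~\ref{prop:key} gives no gain for the part of a kernel that is far from the origin but close to the center. The next lemma handles this part, and it is here that we need $F$ to be independent of $\mu$.

\begin{lemma}\label{lem:split}
Assume that $d_1\ge3d_2-1$. Let $F$ be smooth and supported in $[1/4,4]$, and put $T=\norm{\K_F}_{[p]}$. For every $a\ge1$ there is a decomposition $\K_F=\K'+\K''$ into radial kernels such that $\K'$ is supported in $B(Ca)$, $\norm{\K'}_{[p]}\lesssim T$, and
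\[
\norm{S_a(f*\Psi*\K'')}_q\lesssim a^{-\eps}T\norm{f}_q .
\]
\end{lemma}

\begin{proof}
(1) \textit{Regularity of the multiplier.} The function $K(x)=\int\K_F(x,u)\,du$ is the convolution kernel of $F(-\Delta)$ on $\R^{d_1}$. Testing on $g(u/t)$ with $t\to\infty$ shows that $\norm{K}_p\le T$. We have
\[
F(\tau^2)=\int K(x)\mathcal J(\tau|x|)\,dx,
\]
where $\mathcal J$ is the Fourier transform of the uniform measure on the unit sphere. All derivatives of $\mathcal J(t)$ are $O((1+t)^{-(d_1-1)/2})$. Put
\[
\alpha=\frac{d_1-1}2-\frac{d_1}q=d_1\vt-\frac12 .
\]
By Hölder's inequality, the region $1+|x|\sim2^i$ contributes to $m$ a function whose $C^l$-norm is $O(2^{i(l-\alpha)}T)$, for every $l\in\N$. Our assumptions give
\[
(d_1-2d_2)\vt>\frac{d_1-2d_2}{d_1-d_2-1}\ge\frac12,
\]
that is, $\alpha>2d_2\vt$. Choosing $l>\alpha$, we conclude that
\[
\norm{m^{(j)}}_\infty\lesssim\sum_{i\ge0}2^{-i\alpha}\min(1,2^{(i-j)l})\,T\lesssim2^{-j\alpha}T .
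\]

(2) \textit{The decomposition.} Let $\zeta\in C_c^\infty(\R^{d_2})$ equal $1$ on the unit ball. Put
\[
\K'=\K_F\one_{\{|x|\le a\}}\zeta(u/a^2),\qquad\K''=\K_F-\K' .
\]
Both kernels have $[p]$-norm $O(T)$. Let $b=a^\delta$, where $0<\delta<1$ will be small. The kernel $\K''\one_{\{|x|>b\}}$ satisfies the desired estimate by Proposition~\ref{prop:key}(2) and \eqref{eq:mono}. The remaining part is
\[
\K''\one_{\{|x|\le b\}}=\sum_{j:\,2^{j+2}\ge a}\K_j\one_{\{|x|\le b\}}\big(1-\zeta(u/a^2)\big).
\]
By \eqref{eq:planch} and the rapid decay of $\psi$, we have $\norm{\K_j}_{[2]}+\norm{\K_j}_2\lesssim\norm{m^{(j)}}_\infty$. The Cauchy--Schwarz inequality gives
\[
\norm{\K_j\one_{\{|x|\le b\}}}_1\lesssim b^{d_1/2}2^{jd_2}\norm{m^{(j)}}_\infty .
\]
Hence, by \eqref{eq:RT},
\[
\norm{\K''\one_{\{|x|\le b\}}}_{[p]}\lesssim\sum_{2^{j+2}\ge a}b^{d_1\vt}2^{j(2d_2\vt-\alpha)}T\lesssim a^{-\eps}T
\]
if $\delta$ is small. Now Proposition~\ref{prop:key}(1) applies.
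\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Let $T=\sup_{t>0}\norm{\K_{\eta F(t\,\cdot\,)}}_{[p]}$. The dilations $(x,u)\mapsto(tx,t^2u)$ preserve radial functions, so $F(tL)$ and $F(L)$ have the same norm on $L^p_{\mathrm{rad}}$. Since $\K_{\eta F(t\,\cdot\,)}*_2g=F(tL)(\K_\eta*_2g)$, we obtain $T\lesssim\norm{F(L)}_{L^p_{\mathrm{rad}}\to L^p}$.

The operator $F(L)$ is its own transpose. It therefore remains to prove that $\norm{F(L)f}_q\lesssim T\norm{f}_q$ for $f\in\mathcal S(G)$. We may assume that $F$ is smooth. Indeed, smooth averages of the dilates $F(t\,\cdot\,)$ over $t$ near $1$ do not increase $T$. They converge to $F$ boundedly and almost everywhere, and the spectrum of $L$ is absolutely continuous.

For $k\in\Z$, put
\[
f_k=\tilde\eta(4^{-k}L)f,\qquad h_k=\eta(4^{-k}L)F(L)f,\qquad h=(h_k)_{k\in\Z}.
\]
By Littlewood--Paley theory for $L$, which follows from \cite{Ch91,MaMe90},
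\[
\norm{F(L)f}_q\lesssim\norm{h}_{L^q(\ell^2)},\qquad\Big(\sum_k\norm{f_k}_q^q\Big)^{1/q}\le\norm{(f_k)}_{L^q(\ell^2)}\lesssim\norm{f}_q .
\]
As $h\in L^2(\ell^2)$, the Fefferman--Stein inequality gives $\norm{h}_{L^q(\ell^2)}\lesssim\norm{h^\#}_q$. Here $h^\#$ is the sharp maximal function of the $\ell^2$-valued function $h$.

We rescale by $2^k$ and apply Proposition~\ref{prop:key}(1) and Lemma~\ref{lem:split}, with $a=2^i$, to the multiplier $\eta F(4^k\,\cdot\,)$. This shows that $\norm{h_k}_q\lesssim T\norm{f_k}_q$. It also gives, for every $i\in\N$, a decomposition $h_k=h'_{k,i}+h''_{k,i}$ such that
\begin{align}
S_{2^{i-k}}h'_{k,i}(z)&\lesssim T\,S_{C2^{i-k}}f_k(z)\quad\text{for all }z\in G,\label{eq:near}\\
\norm{S_{2^{i-k}}h''_{k,i}}_q&\lesssim2^{-\eps i}\,T\norm{f_k}_q .\label{eq:far}
\end{align}
For \eqref{eq:near} we used the $L^2$-bound in Proposition~\ref{prop:key}(1) and the support of $\Psi*\K'$.

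It suffices to estimate the mean oscillation of $h$ on the centered balls $zB(2^{-l})$, $l\in\Z$. If $k<l$, then the oscillation of $h_k$ on this ball is $O(2^{k-l}Mh_k(z))$, because $h_k$ is reproduced by convolution with a dilate of $\Phi$ at scale $2^{-k}$. If $k\ge l$, we use the decomposition with $i=k-l$. Together with \eqref{eq:near}, this yields
\[
h^\#\lesssim\sup_kMh_k+T\Big(M\sum_k|f_k|^2\Big)^{1/2}+\sum_{i\ge0}\sup_kS_{2^{i-k}}h''_{k,i}.
\]
We bound the suprema over $k$ by $\ell^q$-norms and take the norm in $L^q$. Since $q>2$, the maximal theorem and \eqref{eq:far} give $\norm{h^\#}_q\lesssim T\norm{f}_q$.
\end{proof}

\section{The critical Sobolev exponent}\label{sec:sob}

\begin{proof}[Proof of Corollary~\ref{cor:sob}]
Let $F$ be supported in $[1/4,4]$. By Theorem~\ref{thm:spectral}, it suffices to show that $\norm{\K_F}_{[p]}\lesssim\norm{F}_{L^2_{d\vt}}$. We use the decomposition \eqref{eq:Kj} and put $a_j=2^{jd\vt}\norm{m^{(j)}}_2$, so that $\norm{a}_{\ell^2}\lesssim\norm{F}_{L^2_{d\vt}}$.

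(1) \textit{A weighted Plancherel estimate.} Let $R=2^j$. On radial functions, $L^\mu$ coincides with $H^\mu=-\Delta+\frac14|\mu|^2|x|^2$. As in \cite[Section 4]{Ni24}, we use the inequality
\[
\norm{(|\mu||x|)^{d_1}v}_2\lesssim\norm{(H^\mu)^{d_1/2}v}_2
\]
from \cite[Proposition 3.3]{ChOu16}. Thus the weight $(|\mu||x|)^{d_1}$ only inserts a factor $\lambda_k^{d_1}$ into \eqref{eq:planch}.

An interval of length $1/R$ in $[0,\Lambda]$, where $\Lambda\ge1$, contains $O(1+\Lambda/(R|\mu|))$ of the points $\sqrt{\lambda_k}$. The function $m^{(j)}$ has spectrum in $[-2R,2R]$, and $\psi$ decays rapidly. Hence the Plancherel--Pólya inequality gives
\begin{equation}\label{eq:weighted}
\norm{(1+|\mu||x|)^{d_1}\K_j^\mu}_2^2\lesssim(1+R|\mu|)\norm{m^{(j)}}_2^2 .
\end{equation}

(2) \textit{One central frequency.} Let $g=\sum_{i\in\Z}g_i$ be a Littlewood--Paley decomposition with $\hat g_i$ supported in $\{1/2\le2^i|\mu|\le2\}$. Choose $\theta\in C_c^\infty(\R^{d_2})$ such that $\hat\theta$ vanishes to order $d_1$ at the origin and has no zeros in $\{1/2\le|\mu|\le2\}$. Let $\rho=2^i\le R^2$ and $\K_{j,i}=\K_j*_2\rho^{-d_2}\theta(\cdot/\rho)$. Then $\norm{\K_j*_2g_i}_p\lesssim\norm{\K_{j,i}}_{[p]}\norm{g_i}_p$. By \eqref{eq:weighted},
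\[
\norm{(1+|x|/\rho)^{d_1}\K_{j,i}^\mu}_2\lesssim(1+\rho|\mu|)^{-d_2}(1+R/\rho)^{1/2}\norm{m^{(j)}}_2 .
\]
The kernel $\K_{j,i}$ is supported where $|x|\lesssim R$ and $|u|\lesssim R^2$. The Cauchy--Schwarz inequality and \eqref{eq:RT} therefore yield
\[
\norm{\K_{j,i}}_{[p]}\lesssim\big(\min(R,\rho)^{d_1}R^{2d_2}\rho^{-d_2}\big)^\vt(1+R/\rho)^{1/2}\norm{m^{(j)}}_2\lesssim2^{-\eps|i-j|}a_j .
\]
The last step uses $(d_1-d_2)\vt>1/2$ when $\rho\le R$.

For $g_{>2j}=\sum_{i>2j}g_i$ we argue in the same way, with $\rho=R^2$, without the weight, and with a function $\theta$ whose Fourier transform has no zeros in the unit ball. This gives
\[
\norm{\K_j*_2g_{>2j}}_p\lesssim R^{d_1\vt}\norm{m^{(j)}}_2\norm{g}_p=2^{-jd_2\vt}a_j\norm{g}_p ,
\]
which is summable in $j$.

(3) \textit{Summation.} Fix $l\in\Z$, and sum over $j\ge\max(0,l)$. The functions $\K_j*_2g_{j+l}$ have their central frequencies in different dyadic annuli. By interpolation between $L^1$ and $L^2$, and then by Hölder's inequality,
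\begin{align*}
\Big\|\sum_j\K_j*_2g_{j+l}\Big\|_p&\lesssim\Big(\sum_j\norm{\K_j*_2g_{j+l}}_p^p\Big)^{1/p}\\
&\lesssim2^{-\eps|l|}\norm{a}_{\ell^{1/\vt}}\Big(\sum_i\norm{g_i}_p^2\Big)^{1/2}.
\end{align*}
Since $p\le2$, the last factor is $O(\norm{g}_p)$ by the inequalities of Minkowski and Littlewood--Paley. Since $1/\vt\ge2$, we have $\norm{a}_{\ell^{1/\vt}}\le\norm{a}_{\ell^2}$. Summing over $l$ finishes the proof.
\end{proof}

\section{Remarks on the range of $p$}\label{sec:remarks}

Some restriction on $p$ is necessary in Theorem~\ref{thm:joint}. Let $\chi$ and $\beta$ be even real bump functions on $\R$ and $\R^{d_2}$, both equal to $1$ near the origin. For large $R$ and $\rho$, let
\[
F(\lambda,\mu)=\chi(R(\lambda-1))\,\beta(\rho\mu).
\]
The operator $F(L,\U)$ is self-adjoint and has norm at least $1$ on $L^2$. Hence it has norm at least $1$ on $L^p$.

Let $K$ be the kernel of $\chi(R(-\Delta-1))$ on $\R^{d_1}$. The kernel of $\chi(R(L-1))$ is a Schwartz function whose integral in $u$ is $K$. Therefore $\K_F-K\otimes\rho^{-d_2}\check\beta(\cdot/\rho)$ tends to zero in $L^1_uL^p_x$ as $\rho\to\infty$, and so
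\[
\limsup_{\rho\to\infty}\norm{\K_F}_{[p]}\lesssim\norm{K}_p\lesssim R^{d_1(1/p-1/2)-1/2}.
\]
The right-hand side tends to zero as $R\to\infty$ if $2d_1/(d_1+1)<p<2$. For these exponents, the bound $\norm{F(L,\U)}_{L^p\to L^p}\lesssim\norm{\K_F}_{[p]}$ is thus false.

Our proof of Theorem~\ref{thm:joint} works for every $p$ for which the conclusion of Theorem~\ref{thm:ls} holds. We do not know the optimal range in either theorem.

\end{document}
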